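# Classical time-periodic leapfrogging vortex rings without exceptional parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** García, Hassainia and Hmidi constructed two coaxial vortex rings that leapfrog periodically under the three-dimensional Euler equations. Their rings are vortex patches of thickness $\varepsilon$, at a distance $\lambda|\ln\varepsilon|^{-1/2}$ with $\lambda$ in a Cantor-like set. We construct time-periodic leapfrogging rings with compactly supported Lipschitz vorticity, so that the velocity is a classical solution. No parameter is excluded: the distance may be any number between a large multiple of $\varepsilon$ and an arbitrary fixed multiple of $|\ln\varepsilon|^{-1/2}$. The gradient of the potential vorticity is carried by a Cantor family of invariant curves inside each core. The gaps of this family are placed asymmetrically around the resonances, which makes the linearized problem coercive in all angular modes $|j|\ge2$.

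## 1. Introduction

Two thin vortex rings with a common axis and equal circulations can overtake each other repeatedly. The flow of the leading ring narrows the trailing one, which gains speed and passes through it, and then the roles are reversed. This motion was described by Helmholtz [He]. We show that it can continue forever in a classical solution of the incompressible Euler equations.

We consider axisymmetric flows without swirl, in the Hamiltonian variables used in [GHH]. Let $\mathsf r$ be the distance to the axis, put $\varrho=\mathsf r^2/2$ and $\mathbf x=(\varrho,z)$, and write the vorticity as $\mathsf r\,q\,e_\phi$. The equations become
$$
\partial_tq+\nabla^\perp\Psi\cdot\nabla q=0,\qquad -\Big(\partial_\varrho^2+\frac1{2\varrho}\partial_z^2\Big)\Psi=q,\qquad \nabla^\perp=(-\partial_z,\partial_\varrho). \tag{1.1}
$$
By scaling, we may give the rings circulation $\pi$ and radius close to $1$.

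### 1.1. Main contribution

Let $\mathsf J(x_1,x_2)=(x_2,-x_1)$. For rings of thickness $\varepsilon$ at distance $d$, the limiting model for the relative position $d\,\xi(t/d^2)$ is
$$
\dot\xi=\frac{\mathsf J\xi}{|\xi|^2}-\alpha\,\xi_1e_2,\qquad \xi(0)=e_1,\qquad \alpha=\tfrac14d^2|\ln\varepsilon| . \tag{1.2}
$$
Its solution winds around the origin with a period $T=T(\alpha)$.

The shape of the cores is described by a radial profile $f$. Put
$$
\Omega_f(r)=\frac1{r^2}\int_0^rf(r')r'\,dr',\qquad V_\rho(s)=\frac{rf'(r)}{\Omega_f(r)-\Omega_f(\rho)},\qquad r=e^s .
$$
We call $f\in C^{1,1}([0,\infty))$ *admissible* if, for some $R>0$, we have $f'<0$ on $[0,R)$, $f=0$ on $[R,\infty)$, $\int_0^Rfr\,dr=\frac12$, and
$$
\int_{\mathbb R}\Big(|\chi'|^2+\tfrac{10}9|\chi|^2+V_R|\chi|^2\Big)ds\ge0\qquad\text{for all }\chi\in H^1(\mathbb R). \tag{1.3}
$$
Remark 1.3 shows that adding a weak tail to a profile is enough to ensure (1.3).

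**Theorem 1.1.** *Let $f$ be admissible and $\alpha_*>0$. There is $\delta_0>0$ such that, for every $\varepsilon,d\in(0,1)$ with*
$$
\varepsilon\le\delta_0\,d,\qquad \tfrac14d^2|\ln\varepsilon|\le\alpha_*, \tag{1.4}
$$
*equation (1.1) has a global solution $q=q_1+q_2$ with the following properties.*

1. *The functions $q_1,q_2\ge0$ are Lipschitz in $(t,\mathbf x)$ and have disjoint compact supports at each time. The three-dimensional velocity is $C^1$ in space and time, and $C^{1,\beta}$ in space for all $\beta<1$.*

2. *We have $\int q_1=\int q_2=\int\varrho q=\pi$. With $\mathsf T=d^2T(\alpha)$ and some $U\in\mathbb R$,*
$$q_k\big(t+\tfrac12\mathsf T,\varrho,z+\tfrac12U\mathsf T\big)=q_{3-k}(t,\varrho,z),\qquad k=1,2 .$$

3. *The centroid of $q_k$ is $Z_k(t)=(\frac12,Ut)+\frac12(-1)^{k+1}d\,\big(\xi(t/d^2)+o(1)\big)$.*

4. *The functions $y\mapsto\varepsilon^2q_k(t,Z_k(t)+\varepsilon y)$ are supported in $|y|\le2R$, are uniformly Lipschitz, and converge to $f(|y|)$ in $W^{1,p}$ for every $p<\infty$.*

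*The limits are taken as $\varepsilon/d\to0$, uniformly in $t\in\mathbb R$ and in the range (1.4).*

**Remark 1.2** (Range of parameters). Theorem 1.1 of [GHH] concerns $d=\lambda|\ln\varepsilon|^{-1/2}$, with $\lambda$ in a subset of asymptotically full measure of a fixed interval $(a,b)$, $a>0$. Here every $\lambda\in[\delta_0^{-1}\varepsilon|\ln\varepsilon|^{1/2},b]$ is allowed. The circulation, the impulse and the period are prescribed exactly, and the periods obtained for a fixed $\varepsilon$ fill an interval.

**Remark 1.3** (Profiles). Let $f_0\in C^{1,1}$ be nonzero, nonincreasing and compactly supported, and put $f=f_0+\epsilon(R-r)_+^2$. If first $\epsilon\to0$ and then $R\to\infty$, the potential $V_R$ converges uniformly to $V_\infty=rf_0'/\Omega_{f_0}$. The operator $-\partial_s^2+1+V_\infty$ is nonnegative, because it annihilates the positive function $r\Omega_{f_0}$. Hence $f$ is admissible, after normalization, for large $R$ and small $\epsilon$. By a diagonal argument, the rescaled cores can converge in $L^p$, $p<\infty$, to any bounded, compactly supported, radially nonincreasing function of mass $\pi$. This includes the patch profile of [GHH].

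**Remark 1.4** (What is not proved). We do not obtain exact patches for the parameters excluded in [GHH]. We also do not know whether the vorticity can be $C^1$. Suppose a $C^1$ solution had a band of regular closed level curves with nonconstant rotation number. Then infinitely many of these curves would consist entirely of periodic particles. We avoid this strong constraint by making $q$ constant near every resonance.

### 1.2. Previous results on vortex rings

Dávila, del Pino, Musso and Wei [DPMW] constructed smooth leapfrogging solutions on bounded intervals of rescaled time, and pointed out the difficulty of finding periodic ones. Donati, Hientzsch, Lacave and Miot [DHLM] treated general concentrated data for short rescaled times. Buttà, Cavallaro and Marchioro [BCM] studied rings of large radius.

Leapfrogging for all time was obtained for planar patches by Hassainia, Hmidi and Masmoudi [HHM], and for rings in [GHH]. Both constructions have discontinuous vorticity and exclude a set of parameters. From [GHH] we take the Hamiltonian variables, the elliptical frame, the half-period symmetry, reversibility, the change of time, and the use of a high-order approximate solution.

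Flattening a transported quantity near resonances is an idea from plasma physics, due to Grad [Gr] and developed by Kraus and Hudson [KH]. Equilibria with finitely many steps were constructed in [BL, ELP]. Castro and Lear [CL] flatten a planar vortex on one annulus to find periodic solutions of the linearized equation. On the KAM side we use counterterms [Mo], the parametrization method [LGJV], and Newton's method with an approximate right inverse [Ze].

### 1.3. Sketch of the proof

**Step 1: A continuum of contours.** We write each core as a superposition of nested patches. Their angular frequencies $\varpi(r)$ are prescribed, and only those lying in a fixed Diophantine set carry vorticity jumps. A counterterm $\Lambda(r)$ enforces the frequencies. In this way the Cantor set sits inside the core and not in the parameter space.

**Step 2: Asymmetric gaps.** The linearized equation reduces to Rayleigh operators with a critical layer in each gap. We make every gap much longer on its inner side. This creates a repulsive point potential at the critical layer and excludes resonances with the waves of the core.

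**Step 3: The centre of the core.** A flat centre would destroy the monotonicity of the frequency. We therefore let the contours accumulate at a conical tip, and work in weighted spaces with a parity condition there.

**Step 4: Newton's method.** We build an approximate solution to high order in $\varepsilon/d$ and correct it by a Newton scheme with losses of angular analyticity only.

**Step 5: Removal of the counterterm.** Schauder's theorem provides a frequency function for which $\Lambda=0$.

## 2. Filament dynamics and Green function

We put
$$\delta=\varepsilon/d,\qquad \delta_1=\varepsilon+\delta^2,\qquad \tau=t/d^2,$$
and a dot denotes $\partial_\tau$. All constants, and the symbols $O$ and $o$ as $\delta\to0$, are uniform in the range (1.4). Since $\varepsilon\le\delta$, we have $d^2\le4\alpha_*/|\ln\delta|$. Therefore
$$
d=o(1),\qquad \varepsilon^2|\ln\varepsilon|\le C\delta^2,\qquad \delta_1\le2\delta,\qquad \delta_1^2=o(\delta^2). \tag{2.1}
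$$
Functions of $\tau$ are $T$-periodic, $g^\star(\tau)=g(\tau+T/2)$, and $\langle\cdot\rangle$ denotes an average. We write $\mathsf R=\operatorname{diag}(1,-1)$ and $x\wedge x'=\mathsf Jx\cdot x'$. Products of vectors are extended bilinearly to $\mathbb C^2$.

### 2.1. The limiting orbit

For $U_1\in\mathbb R$ and paths with $P(-\tau)=\mathsf RP(\tau)$ and $\langle P_1\rangle_\tau=0$, define
$$
\mathcal P(P,U_1)=\dot P+U_1e_2-\frac{\mathsf J(P-P^\star)}{2|P-P^\star|^2}+\alpha P_1e_2 .
$$
Its values satisfy $g(-\tau)=-\mathsf Rg(\tau)$.

**Lemma 2.1.** *We have $\mathcal P(\xi/2,0)=0$. In these symmetry classes, $D\mathcal P(\xi/2,0)$ is invertible from $H^1\times\mathbb R$ to $L^2$ and from $C^{n+1}\times\mathbb R$ to $C^n$, uniformly for $0\le\alpha\le\alpha_*$.*

*Proof.* System (1.2) is $\dot\xi=\mathsf J\nabla\mathsf h$ with $\mathsf h=\ln|x|+\alpha x_1^2/2$. The level sets of $\mathsf h$ are radial graphs $|x|=\rho(\theta)$, and $\rho$ has positive derivative with respect to the level. The period equals
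$$\int_0^{2\pi}\frac{d\theta}{\rho^{-2}+\alpha\cos^2\theta},$$
so it also has positive derivative. The symmetries of $\mathsf h$ give $\xi(-\tau)=\mathsf R\xi(\tau)$ and $\xi^\star=-\xi$. This proves the first claim.

The differential is a compact perturbation of the isomorphism $(\hat P,\hat U_1)\mapsto\partial_\tau\hat P+\hat U_1e_2$. Consider an element of its kernel. The sum $\Sigma=\hat P+\hat P^\star$ solves $\dot\Sigma+2\hat U_1e_2=-\alpha\Sigma_1e_2$. By the normalizations, $\Sigma=0$ and $\hat U_1=0$. The difference $\hat P-\hat P^\star$ solves the variational equation of (1.2), with initial value parallel to $e_1$. It is periodic and the derivative of the period is not zero, so it vanishes. Uniformity follows by compactness in $\alpha$. ∎

### 2.2. The kernel

We have $\Psi=\int G(\cdot,\mathbf x')q(\mathbf x')\,d\mathbf x'$, where
$$
G=\frac{\sqrt{\mathsf r\mathsf r'}}{2\pi}\,\mathcal J\Big(\frac{(\mathsf r-\mathsf r')^2+(z-z')^2}{\mathsf r\mathsf r'}\Big).
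$$
We use the classical expansion $\mathcal J(\varsigma)=-\frac12J_1(\varsigma)\ln\varsigma+J_2(\varsigma)$, with $J_1,J_2$ analytic near $0$ and $J_1(0)=1$; see [GS] and [GHH, Appendix C].

For a point $Z$ with first coordinate $a^2/2$, put $S=\operatorname{diag}(a^{1/2},a^{-1/2})$ and $\eta=\varepsilon a^{-3/2}$. Substitution gives $G(Z+\varepsilon Sx,Z+\varepsilon Sx')=-a\,\mathsf G_\eta(x,x')$, with
$$
\mathsf G_\eta=\frac{\mathsf k_1}{4\pi}\ln Q+\frac{\mathsf k_1\ln\eta+\mathsf k_2}{2\pi},\qquad
Q=\frac{4(x_1-x_1')^2}{\big(\sqrt{1+2\eta x_1}+\sqrt{1+2\eta x_1'}\big)^2}+(x_2-x_2')^2 . \tag{2.2}
$$
Here $\mathsf k_1,\mathsf k_2$ are holomorphic functions of $(\eta x,\eta x')$ near the origin, and $\mathsf k_1=1+\frac\eta2(x_1+x_1')+O(\eta^2)$.

We denote the first term of $\mathsf G_\eta$ by $\mathsf G^s_\eta$. It is holomorphic in $\eta$ and is the planar Newtonian kernel when $\eta=0$. By (2.1), the derivatives of order at least two of the second term are $O(\delta^2)$. Finally, $\mathsf G_\eta$ is a fundamental solution of
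$$
\partial_1^2+(1+2\eta x_1)^{-1}\partial_2^2. \tag{2.3}
$$

## 3. Cantor sets and vorticity profiles

Put $\gamma=\delta^{1/2}$ and $\mu=2\pi\delta^2/T$. Let $\kappa$ be a large constant, to be fixed in Proposition 5.1. To each irreducible fraction $l/n$ we attach the *gap*
$$
\mu\,\big(\,l/n-\gamma e^{-\kappa}n^{-4},\ l/n+\gamma n^{-4}\,\big),
$$
and we let $K\subset\mathbb R$ be the complement of all the gaps.

Let $\bar a=1+o(1)$ be the constant defined at the end of Section 4. It depends only on $\varepsilon,d,f$. Choose $\varpi_0\in\mu\big(\mathbb Z+\frac{\sqrt5-1}2\big)$ with $|\varpi_0-\bar af(0)/2|\le\mu$. Then
$$
|\varpi_0-\mu l/n|\ge\frac{\mu}{3n^2}\qquad\text{for all }l/n, \tag{3.1}
$$
so $\varpi_0\in K$. The set
$$
\mathcal S=\big\{(\varpi,m):\ \varpi(0)=\varpi_0,\ \ \|\varpi'-\bar a\Omega_f'\|_{L^\infty(0,2R)}\le\gamma^{1/2},\ \ |m-f(0)|\le\gamma\big\}
$$
is convex and compact in $C([0,2R])\times\mathbb R$. Until Section 8.2 we fix $(\varpi,m)\in\mathcal S$, and all estimates are uniform on $\mathcal S$.

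The function $\Omega_f'(r)=r^{-3}\int_0^rf'(r')r'^2dr'$ is Lipschitz and strictly negative on $[0,2R]$. Hence $\varpi$ is decreasing and uniformly bi-Lipschitz. We define
$$
\mathcal K=\varpi^{-1}\big(K\cap[\bar a\Omega_f(3R/2),\varpi_0]\big).
$$
This compact set contains $0$.

**Lemma 3.1.**

1. *For $0\le r\le R$ we have $|[0,r]\setminus\mathcal K|\le C\gamma r$.*
2. *Let $c=\mu l/n\in[\varpi(R),\varpi_0]$ with $n\le\gamma^{-1/2}$. The integral of $|\cdot-c|^{-1}$ over the part of $[\varpi(R),\varpi_0]$ covered by the gaps of the other fractions is $O(\gamma^{1/2})$.*

*Proof.* By (3.1), a gap with denominator $n$ can meet $[\varpi_0-\mu x,\varpi_0]$ only if $x\ge1/(4n^2)$. There are then at most $C(1+nx)\le Cn^2x$ such gaps. Their total length, summed over $n$, is at most $C\gamma\mu x$. This proves (1).

For (2), the other fractions with denominator $n'$ are at distance at least $1/(nn')$ from $l/n$, and at least $1/n'$ from each other. Their gaps are much shorter than the first distance. They contribute at most $C\gamma n'^{-4}\big(nn'+n'\ln(n'/\mu)\big)$, and we sum over $n'$. ∎

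We define the profile $F$ by
$$
F'=(\lambda_1+\lambda_2r)f'\,\mathbf 1_{\mathcal K},\qquad F(R)=0,\qquad F(0)=m,\qquad \int_0^RFr\,dr=\tfrac12 .
$$
The last two conditions form a linear system for $(\lambda_1,\lambda_2)$. Its determinant is close to
$$\int|f'|\int r^3|f'|-\int r|f'|\int r^2|f'|>0.$$
Lemma 3.1(1) therefore gives
$$
|\lambda_1-1|+|\lambda_2|+\|F-f\|_\infty+\|\Omega_F'-\Omega_f'\|_\infty\le C\gamma . \tag{3.2}
$$
In particular $F$ is nonincreasing and uniformly Lipschitz.

## 4. The contour dynamics functional

### 4.1. Function spaces

Put $y=re^{\theta\mathsf J}e_1$ and $s=\ln r$. For $\frac18\le\sigma\le1$, let $\mathcal A_\sigma$ be the Banach algebra of bounded functions $g(r,\theta)$ on $\mathcal K\times\{|\operatorname{Im}\theta|<\sigma\}$ that are $2\pi$-periodic and holomorphic in $\theta$, are uniformly Lipschitz in $r$, and satisfy
$$g(0,\theta+\pi)=g(0,\theta).$$
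Elements of $\mathcal A_\sigma$ and of $\operatorname{Lip}(\mathcal K)$ are extended to $r\ge0$ by affine interpolation, and as constants beyond $\max\mathcal K$. This does not increase their norms. The spaces $r^2\mathcal A_\sigma$ and
$$\mathcal X_\sigma=re^{\theta\mathsf J}\mathcal A_\sigma^2$$
carry the norm of their last factor.

Suppose that $X-y$ and $\partial_\theta(X-y)$ are small in $\mathcal X_\sigma$. A *slice* of $X$ is a map $y\mapsto X(r,\theta+\zeta)$ with $\theta$ real and $|\operatorname{Im}\zeta|<\sigma$. We denote it again by $X$. On $|y|\le4R$ it equals $e^{\zeta\mathsf J}\tilde X$, with $\tilde X$ close to the identity in Lipschitz norm, and
$$
X(0)=0,\qquad X(y)+X(-y)=O(r^2),\qquad DX(y)-DX(-y)=O(r). \tag{4.1}
$$
The matrix $e^{\zeta\mathsf J}$ preserves the scalar product. So $Q(X(y),X(y'))/|y-y'|^2$ is close to $1$ for small $\eta$, and kernels have the same size on slices as in the real case. Integral identities proved for real maps hold on slices by analytic continuation in $(\zeta,\tilde X)$.

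### 4.2. Potential estimates

In this subsection $\eta$ is small and complex, $|\mathbf b|\le1$, and $\mathsf G^s(x,x')=\mathsf G^s_\eta(x-\mathbf b,x'-\mathbf b)$.

**Lemma 4.1.** *Let $X$ be a slice, $\Gamma$ a component of $\nabla_x\mathsf G^s$, and $w$ a function supported in $|y|\le R$. Put $I(y)=\int\Gamma(X(y),X(y'))w(y')\,dy'$. For $|y|\le2R$ the following hold.*

1. *If $|w|\le1$ and $|w(y)+w(-y)|\le r$, then $|I(y)-I(0)|\le Cr$.*
2. *If $|w|\le r^{2/3}$, then $I(y)=I(0)+\mathsf B\cdot X(y)+O(r^{5/3})$ for a constant vector $\mathsf B=O(1)$.*
3. *If $|w|\le r$ and $|w(y)-w(-y)|\le r^{5/3}$, the remainder in (2) is $O(r^2)$.*

*Proof.* In cases (2) and (3), take $\mathsf B=\int\nabla_x\Gamma(0,X(y'))w\,dy'$. Fix a large constant $C_0$. On $r'\le C_0r$, every term has the required size by the bounds $|\Gamma|\le C/|y-y'|$ and $|\nabla_x\Gamma(0,X(y'))|\le Cr'^{-2}$.

On $r'>C_0r$, expand $\Gamma$ along the segment from $0$ to $X(y)$. On this segment $|\nabla_x^n\Gamma|\le Cr'^{-1-n}$. The second-order remainder gives (2).

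In case (1) take $n=1$, and in case (3) take $n=2$. The remainder of order $n+1$ contributes $O(r^n)$. It remains to bound $\int_{r'>C_0r}\nabla_x^n\Gamma(0,X(y'))w\,dy'$. By (2.2) and (4.1), this kernel has parity $(-1)^{n+1}$ in $y'$, up to an error $O(r'^{-n})$. The leading part of $w$ has the opposite parity. After pairing $y'$ with $-y'$, the integrand is $O(r'^{-4/3})$, which is integrable. ∎

**Lemma 4.2.** *Let $\psi(x)=\int\mathsf G^s(x,X(y'))F(r')\det DX(y')\,dy'$. The map $(X,\eta,\mathbf b)\mapsto\nabla\psi(X)-\nabla\psi(0)$ is bounded and holomorphic with values in $\mathcal X_\sigma$. The Hessian $\nabla^2\psi(X)$ is bounded and holomorphic in the same variables.*

*Proof.* For real $X$ put $\tilde q=F\circ X^{-1}$. The operator $\partial_l^+=\partial_{x_l}+\partial_{x_l'}$ preserves logarithmic singularities, and integration by parts gives
$$
\partial_i\partial_l\psi=\int\partial_{x_i}\mathsf G^s\,\partial_l\tilde q+\int\partial_l^+\mathsf G^s\,\partial_i\tilde q+\int\partial_i^+\partial_l^+\mathsf G^s\,\tilde q .
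$$
Change variables to $y'$ and continue analytically. The last two integrals are Lipschitz in $y$. The first has density $\det DX\,DX^{-T}\nabla F$, which is odd up to $O(r)$ by (4.1). Lemma 4.1(1) shows that $\nabla^2\psi(X(y))=\nabla^2\psi(0)+O(r)$.

Write $X=re^{\theta\mathsf J}Y$ and $v=\nabla\psi(X)-\nabla\psi(0)$. Then
$$\partial_rv=\nabla^2\psi(X)\,\partial_rX=\nabla^2\psi(0)\,e^{\theta\mathsf J}Y(0,\theta)+O(r).$$
Hence $v/r$ is Lipschitz in $r$ and has the required parity at $r=0$. The integrals are pointwise holomorphic and the bounds are uniform, so the maps are holomorphic. ∎

### 4.3. The equations

A *state* is $\mathsf u=(X,\omega,\Theta,P,U_1)$, where $X(\tau)\in\mathcal X_\sigma$, the functions $\omega(\tau)$ and $\Theta$ belong to $\operatorname{Lip}(\mathcal K)$, and $(P,U_1)$ is as in Section 2.1. We require
$$
X(-\tau,r,-\theta)=\mathsf RX(\tau,r,\theta),\qquad \omega(-\tau)=\omega(\tau),\qquad \langle\omega\rangle_\tau=0,\qquad \langle X\wedge\partial_\theta X\rangle_\theta=r^2 .
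$$
The norm $\|\mathsf u\|_\sigma$ is the sum of the $C^0_\tau$ norms of $X,\partial_\theta X,\dot X,\omega,\Theta,P,\dot P,U_1$ in their respective spaces.

The last constraint says that the contour $X(\tau,r,\cdot)$ encloses area $\pi r^2$. Near $X=y$, multiplication by a function of $(\tau,r)$ identifies it biholomorphically with the affine constraint $\langle X\cdot y\rangle_\theta=r^2$. We use this chart whenever we add states. Complex states serve only for Cauchy estimates.

To a state we associate
$$
U=\tfrac14|\ln\varepsilon|+\frac{U_1}d,\qquad Z=(\tfrac12,Ud^2\tau)+dP,\qquad a=\sqrt{1+2dP_1},\qquad a_0=\langle a\rangle_\tau,
$$
the corresponding $S$ and $\eta$, and the barycentre $\mathbf b=\frac1\pi\int XF\det DX\,dy$. We define $q_1$ by
$$
q_1\big(d^2\tau,\ Z+\varepsilon S(X(\tau,y)-\mathbf b)\big)=\varepsilon^{-2}F(|y|), \tag{4.2}
$$
and by $0$ elsewhere. We define $q_2$ in the same way from $X^\star$ and $P^\star$. Since $F$ is constant on the gaps, these functions do not depend on how $X$ is extended.

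Let $\Psi$ be the stream function of $q_1+q_2$, and put
$$
\psi(x)=-\Psi\big(Z+\varepsilon S(x-\mathbf b)\big),\qquad
H(x)=\psi(x)-\psi(0)-\nabla\psi(0)\cdot x-\delta^2\frac{\dot a}{2a}x_1x_2 .
$$
With
$$
\Omega=\frac a{a_0}\varpi+\omega,\qquad \Lambda=\frac\varpi{a_0}-\Omega_F+\Theta,\qquad \mathcal D=\delta^2\partial_\tau+\Omega\,\partial_\theta ,
$$
the two errors are
$$
E=\mathcal DX-\mathsf J\nabla H(X)-a\Lambda\,\mathsf JX\quad(r\in\mathcal K),\qquad
e_P=\dot P+dUe_2-\frac d\pi\int q_1\nabla^\perp\Psi\,d\mathbf x . \tag{4.3}
$$
Write $E=e_\perp N+e_\parallel\partial_\theta X$, where $N=-\mathsf J\partial_\theta X/(\partial_\theta X\cdot\partial_\theta X)$. We set
$$\mathcal F(\mathsf u)=(e_\perp,e_\parallel,e_P),$$
and measure it in the norm $\|\cdot\|_\sigma$ of $C^0_\tau(r^2\mathcal A_\sigma\times\mathcal A_\sigma\times\mathbb R^2)$. Explicitly,
$$
e_\perp=E\wedge\partial_\theta X=\delta^2\dot X\wedge\partial_\theta X+\partial_\theta\big[H(X)+\tfrac12a\Lambda\,X\cdot X\big]. \tag{4.4}
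$$
The area constraint gives $\langle e_\perp\rangle_\theta=0$. Moreover $e_\perp$ is odd and $e_\parallel$ is even in $(\tau,\theta)$, and $e_P(-\tau)=-\mathsf Re_P(\tau)$. These conditions are part of the definition of the target space. All operators below respect the corresponding symmetries.

**Lemma 4.3.** *If $\mathsf u$ is real, $\mathcal F(\mathsf u)=0$, and $\Lambda=0$ on $\mathcal K$, then $q_1+q_2$ solves (1.1).*

*Proof.* Each contour with $r\in\mathcal K$ moves with the normal velocity of $\delta^{-2}\mathsf J\nabla H$. We have $S\mathsf JS=\mathsf J$, and the last term of $H$ accounts for $\dot S$. So the physical contours are transported by $\nabla^\perp\Psi+\mathbf v(t)$, where $\mathbf v$ depends only on time.

The function $q_1$ is the superposition of the indicator functions of their interiors, with weight $-\varepsilon^{-2}F'(r)\,dr$. Hence it is transported by the same field. Its centroid is $Z$, so
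$$\frac{dZ}{dt}=\frac1\pi\int q_1\nabla^\perp\Psi\,d\mathbf x+\mathbf v.$$
The equation $e_P=0$ gives $\mathbf v=0$. A shift by half a period gives the same conclusion for $q_2$. ∎

Let $H^0$ be the planar Newtonian potential of $F\circ X^{-1}$ minus its affine Taylor polynomial at $0$. Write $H=aH^0+H^1$.

**Lemma 4.4.** *The map $\mathcal F$ is bounded and holomorphic on a complex ball of fixed radius around $(y,0,0,\xi/2,0)$. On this ball,*
$$
\|\nabla H^1(X)\|_{\mathcal X_\sigma}+\|\nabla^2H^1(X)\|_\infty\le C\delta_1,\qquad e_P=\mathcal P(P,U_1)+\mathcal R,\qquad \mathcal R=o(1),
$$
*where $\mathcal R(\tau)$ depends only on $X,X^\star,P,P^\star$ at time $\tau$. The same holds when $n$ further time derivatives are included in all the norms.*

*Proof.* Lemma 4.2 controls the singular part of the self-induced field. By Cauchy's estimate in $\eta$, its contribution to $H^1$ is $O(\varepsilon)$. The regular part of (2.2) and the last term of $H$ contribute $O(\delta^2)$. So does the second ring, because $|\nabla^nG|\le C_nd^{-n}$ for $n\ge1$ on a complex neighbourhood of size comparable to $d$ of the two centroids.

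By the symmetry of $G$, the self-induced part of the integral in (4.3) is $\frac12e_2\iint(\partial_\varrho+\partial_{\varrho'})G\,q_1q_1$. By (2.2),
$$(\partial_\varrho+\partial_{\varrho'})G=\frac{|\ln\varepsilon|}{2\pi a}+O(1+|\ln Q|).$$
After multiplication by $d/\pi$, this part equals
$$
\frac{d|\ln\varepsilon|}{4a}e_2+O(d)=\Big(\frac{d|\ln\varepsilon|}4-\alpha P_1\Big)e_2+O(d).
$$
The other ring contributes $\frac{\mathsf J(P-P^\star)}{2|P-P^\star|^2}+O(d|\ln d|+\delta)$. This proves the formula for $e_P$.

Apart from $a_0$, all these expressions are holomorphic functions of the state and its time derivative at times $\tau$ and $\tau+T/2$. This gives the last assertion. ∎

By Lemma 2.1 and the implicit function theorem, the equation $e_P=0$ with $X=y$ has a solution $(P^0,U_1^0)=(\xi/2,0)+o(1)$. It is smooth in $\tau$, with uniform bounds. We put
$$\mathsf u_0=(y,0,0,P^0,U_1^0).$$
The same equation with $f$ in place of $F$ does not involve $(\varpi,m)$. We define $\bar a$ as the value of $a_0$ for its solution. By (3.2), the two solutions differ by $O(\gamma)$. Hence every state within $O(\delta)$ of $\mathsf u_0$ satisfies
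$$
|a_0-\bar a|\le Cd\gamma . \tag{4.5}
$$

## 5. The Rayleigh operator

For $j\ne0$, $c\in\mu\mathbb Z/j$, and real $a_0$ satisfying (4.5), put
$$
L=-\partial_s^2+j^2+V,\qquad V(s)=\frac{a_0\,rF'(r)}{\varpi(r)-c}.
$$
We give $H^1(\mathbb R)$ the norm $(\|\chi'\|_2^2+j^2\|\chi\|_2^2)^{1/2}$, and $H^{-1}$ the dual norm. We write $H^{\pm1}_\nu=e^{\nu s}H^{\pm1}$ and fix $\nu=5/3$.

**Proposition 5.1.** *If $\kappa$ is large and then $\delta$ is small, $V:H^1_\nu\to H^{-1}_\nu$ is uniformly bounded and $L:H^1_\nu\to H^{-1}_\nu$ is invertible. Moreover:*

1. *$\|L^{-1}\|\le C$ if $|j|\ge2$ or $c=0$.*
2. *If $|j|=1$, then $\|L^{-1}\|\le C\delta^{-4/5}$, and $\|L^{-1}g\|_{H^1_\nu}\le C\|g\|_{H^{-1}_{\nu+1}}$ for $g$ supported in $r\le2R$.*

*Proof.* **Step 1: The potential.** Let $\|V\|_{\rm ul}$ be the supremum of the $L^1$ norms of $V$ on unit intervals. Then
$$
\int|V||\chi|^2\le C|j|^{-1}\|V\|_{\rm ul}\|\chi\|_{H^1}^2 . \tag{5.1}
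$$
If $c>\varpi_0$, then $0\le V\le C$. If $c\le\varpi(R)$, then $(1+o(1))V_R\le V\le0$, and $|V_R|\le Cr$.

In the remaining case $c=\varpi(r_c)$ with $0<r_c<R$, and
$$V=(1+O(\gamma^{1/2}))\,\mathbf 1_{\mathcal K}V_{r_c}.$$
We can write $V_\rho=b(r,\rho)\,r/(r-\rho)$, where $b\ge0$ is Lipschitz and $b(0,0)=3$. With $s_c=\ln r_c$ and $b_c=b(r_c,r_c)$, this gives
$$
V_{r_c}=\frac{b_c}{s-s_c}\mathbf 1_{|s-s_c|<1}+O(1) \tag{5.2}
$$
uniformly. In particular, $\operatorname{p.v.}V_{r_c}$ is a uniformly bounded form on $H^1$.

The gap at $c$ corresponds to an interval $I=(s_c-g_-,s_c+g_+)$. By (3.1), and since $\varpi$ decreases,
$$
C^{-1}\gamma\mu j^{-4}\le g_\pm\le C\gamma,\qquad g_-/g_+=e^\kappa(1+o(1)).
$$
Thus $\|V\|_{\rm ul}\le C\ln(|j|/\delta)$. By (5.1), $V$ is $o(1)$ as a form when $|j|>\gamma^{-1/2}$.

For $|j|\le\gamma^{-1/2}$ we have
$$
\|V-\mathbf 1_{\mathbb R\setminus I}V_{r_c}\|_{\rm ul}=o(1). \tag{5.3}
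$$
Indeed, the factor $1+O(\gamma^{1/2})$ costs $O(\gamma^{1/2}|\ln\delta|)$. The other gaps are controlled by Lemma 3.1(2) within distance $1$ of $s_c$, and by Lemma 3.1(1) elsewhere. Computing the principal value over $I$ from (5.2), we obtain
$$
\int V|\chi|^2=\operatorname{p.v.}\!\int V_{r_c}|\chi|^2+\kappa b_c|\chi(s_c)|^2+o(1)\|\chi\|_{H^1}^2 . \tag{5.4}
$$
This proves that $V$ is bounded in all cases.

**Step 2: The modes $|j|\ge2$.** We have
$$
\operatorname{Re}\int\bar\chi\,e^{-\nu s}L(e^{\nu s}\chi)=\int|\chi'|^2+(j^2-\nu^2+V)|\chi|^2,\qquad j^2-\nu^2\ge\tfrac{11}9 .
$$
By the Lax–Milgram lemma, it suffices to prove that this form is coercive. This is clear when $c>\varpi_0$ or $|j|>\gamma^{-1/2}$. When $c\le\varpi(R)$, it follows from (1.3) and the boundedness of $V_R$.

In the remaining case we use (5.4), and we may take $j=2$. Put
$$
\mathcal Q(\chi)=\int\big(|\chi'|^2+\tfrac{11}9|\chi|^2\big)+\operatorname{p.v.}\!\int V_{r_c}|\chi|^2 .
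$$
As $r_c\to R$, we have $b_c\to0$, and the bounded part in (5.2) tends to $V_R$ in $L^1$. By (1.3), there is $R_1<R$ such that $\mathcal Q$ is uniformly coercive for $r_c\ge R_1$.

For $r_c\le R_1$ we have $b_c\ge b_1>0$. Write $\chi=\chi_0+\chi(s_c)\chi_1$, where $\chi_1$ is a fixed bump centred at $s_c$ and $\chi_0(s_c)=0$. The function $g=r(\Omega_f(r)-\Omega_f(r_c))$ solves $-g''+g+V_{r_c}g=0$ and vanishes only at $s_c$. Therefore
$$
\int|\chi_0'|^2+(1+V_{r_c})|\chi_0|^2=\int g^2|(\chi_0/g)'|^2\ge0
$$
for $\chi_0$ compactly supported away from $s_c$. The inequality extends to all $\chi_0$ by density. So $\mathcal Q(\chi_0)\ge\frac29\|\chi_0\|_2^2$.

On the other hand, (5.2) and $|\chi_0(s)|^2\le|s-s_c|\,\|\chi_0'\|_2^2$ give $\mathcal Q(\chi_0)\ge\frac12\|\chi_0'\|_2^2-C\|\chi_0\|_2^2$. Combining the two bounds, $\mathcal Q(\chi_0)\ge c_0\|\chi_0\|_{H^1}^2$ for some $c_0>0$. Consequently
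$$
\mathcal Q(\chi)+\kappa b_c|\chi(s_c)|^2\ge\tfrac12c_0\|\chi_0\|_{H^1}^2+(\kappa b_1-C)|\chi(s_c)|^2,
$$
where $c_0$ and $C$ do not depend on $\kappa$. We now fix $\kappa$ with $\kappa b_1\ge C+1$.

**Step 3: The modes $|j|=1$.** Put $s_*=\min(\ln|c-\varpi_0|,0)$. By (3.1), $e^{-s_*}\le C\delta^{-2}$, and $s_*=O(1)$ if $c=0$. We claim that
$$
V=3\cdot\mathbf 1_{[s_*,0]}+V_1'+V_2,\qquad \|V_1\|_2\le C,\qquad \int_{s'}^s|V_2|\le C+o(1)(s-s'),
$$
with $V_1$ supported in an interval of length $2$.

Suppose there is a critical radius. Then $|s_c-s_*|\le C$. The potential $V_{r_c}$ is $O(r/r_c)$ for $s<s_c-1$, and is $3+O(r+r_c/r)$ for $s>s_c+1$. We take for $V_1$ a primitive of $b_c(s-s_c)^{-1}\mathbf 1_{\mathbb R\setminus I}$ on $|s-s_c|<1$, corrected by an affine function so that it vanishes at both ends. It is $O(1+|\ln|s-s_c||)$, and (5.3) proves the claim.

If $c>\varpi_0$, the same asymptotics hold with $c-\varpi_0$ in place of $r_c$, up to the factor $(1+o(1))\mathbf 1_{\mathcal K}$, and there is no singularity. If $c\le\varpi(R)$, then $V$ is bounded in $L^1$ and $s_*=O(1)$. In both cases we take $V_1=0$.

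Write $g=g_0+g_1'$ with $g_0,g_1$ in the weighted $L^2$ space. With $v=\phi'-V_1\phi+g_1$, the equation $L\phi=g$ becomes
$$
\phi'=V_1\phi+v-g_1,\qquad v'=\big(1+3\cdot\mathbf 1_{[s_*,0]}+V_2-V_1^2\big)\phi-V_1v-g_0+V_1g_1 .
$$
By Gronwall's lemma, the propagator from $s'$ to $s>s'$ is bounded by
$$
C\exp\Big((1+o(1))(s-s')+\big|[s',s]\cap[s_*,0]\big|\Big).
$$
Since $\nu>1$, the unique solution in $H^1_\nu$ is given by Duhamel's formula from $-\infty$. We estimate it by Young's inequality on unit intervals.

The length in the exponent is at most $\frac35(s-s')+\frac25|s_*|$, and $1+\frac35<\nu$. Hence $\|L^{-1}\|\le Ce^{2|s_*|/5}$, which gives the bound $C\delta^{-4/5}$ and the case $c=0$. The same length is also at most $\max(-s',0)$. For $g$ supported in $r\le2R$, this factor is absorbed by the extra weight in $H^{-1}_{\nu+1}$. ∎

## 6. Linearization

### 6.1. Structure of the linearized operator

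Variations are denoted by hats. Write
$$\hat X=hN+k\,\partial_\theta X,\qquad h\in r^2\mathcal A_\sigma,\quad k\in\mathcal A_\sigma.$$
The area constraint means $\langle h\rangle_\theta=0$. Since $F\circ X^{-1}$ is a superposition of patches, its variation is the image under $X$ of the measure $W\,ds\,d\theta$, where
$$W=-rF'h.$$

Let $\Phi$ be the variation of $H(x)+\frac12a\Lambda\,x\cdot x$ at fixed $x$, evaluated at $x=X$. In the variation of (4.4), use
$$\partial_\tau\hat X\wedge\partial_\theta X+\dot X\wedge\partial_\theta\hat X=\dot h+\partial_\theta(\dot X\wedge\hat X)$$
and substitute $\delta^2\dot X$ from (4.3). This gives
$$
\hat e_\perp=\mathcal Dh+\partial_\theta\Phi+\partial_\theta(E\wedge\hat X). \tag{6.1}
$$
The variations $k$ and $\hat\omega$ do not change the vorticity. Their contribution to the tangential error is
$$
\hat e_\parallel=\mathcal Dk+\hat\omega+k\,\partial_\theta e_\parallel-e_\parallel\,\partial_\theta k . \tag{6.2}
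$$

Define
$$
\psi_W(x)=\iint\mathsf G_\eta(x-\mathbf b,X(y')-\mathbf b)\,W\,ds'd\theta',\qquad
\mathcal NW=\psi_W(X)-\psi_W(0)-\nabla\psi_W(0)\cdot X .
$$
Let $\mathcal N_0$ be the corresponding planar operator at $X=y$. It is the inverse of $\Delta=\partial_s^2+\partial_\theta^2$ between the spaces $e^{\nu s}H^{\pm1}(\mathbb R\times\mathbb T)$. Indeed, $\Delta$ is invertible there because $\nu\notin\mathbb Z$. For compactly supported bounded $W$, the function $\mathcal N_0W$ is $O(r^2)$ at $0$ and $O(r)$ at infinity, so it lies in the right space.

Let $|W|_-$ be the norm of $W$ in $e^{\nu s}H^{-1}(\mathbb R\times\mathbb T)$ at a given time. The variations of $\mathbf b$, of $\mathcal R$, and of $d^2$ times the Hessian of the second ring's stream function are integrals of $W$ and $W^\star$ against uniformly Lipschitz functions of $y$. Therefore
$$
\hat e_P=\mathcal M(\hat P,\hat U_1)+O(|W|_-+|W^\star|_-), \tag{6.3}
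$$
where $\mathcal M$ is within $o(1)$ of the isomorphism of Lemma 2.1.

Suppose now that $\|\mathsf u-\mathsf u_0\|_\sigma=O(\delta)$ and $\hat\Theta=0$. Then $\partial_\theta\Phi=\partial_\theta(a\mathcal NW+\Phi^1)$, where $\langle\Phi^1\rangle_\theta=0$ and, at each time,
$$
\|\partial_\theta\Phi^1\|_{r^2\mathcal A_\sigma}\le C\delta\big(|\hat P|+|\hat P^\star|+|\partial_\tau\hat P|+\langle|\hat P|\rangle_\tau+|W|_-+|W^\star|_-\big). \tag{6.4}
$$
To see this, note that $\Phi^1$ has two kinds of terms. The first are the variations of $H^1$ through $P,P^\star,\dot P,\mathbf b,\mathbf b^\star$ and $W^\star$. They are $O(\delta_1)$ by the proof of Lemma 4.4 and Cauchy's estimates. The second are $\hat aH^0(X)$ and $\frac12\widehat{a\Lambda}\,X\cdot X$. They are independent of $\theta$ when $X=y$, so their angular derivatives carry a factor $O(\delta)$.

### 6.2. Invertibility of the normal operator

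Below, $p$ is an absolute constant which may be increased finitely many times, and $\frac18\le\sigma'<\sigma$.

**Proposition 6.1.** *Let $\mathsf u$ be real, with*
$$
\|\mathsf u-\mathsf u_0\|_\sigma\le C\delta,\qquad \sup_\tau\|\omega\|_{\rm Lip}\le C(\delta_1^2+\delta^3). \tag{6.5}
$$
*For every $g$ in the target space, the system*
$$
\mathcal Dh+\partial_\theta(a\mathcal NW+\Phi^1)=g_\perp,\qquad \hat e_P=g_P,\qquad \langle h\rangle_\theta=0, \tag{6.6}
$$
*has a unique solution $(h,\hat P,\hat U_1)$. Its norm in $C^1_\tau(r^2\mathcal A_{\sigma'}\times\mathbb R^2)\times\mathbb R$ is at most $C\delta^{-p}(\sigma-\sigma')^{-p}\|g\|_\sigma$.*

*The time-independent equation*
$$
\partial_\theta\Big(\frac\varpi{a_0}h+\mathcal N_0W\Big)=g_\perp,\qquad \langle h\rangle_\theta=0, \tag{6.7}
$$
*has a unique solution, and $\|h\|_{r^2\mathcal A_{\sigma'}}\le C(\sigma-\sigma')^{-p}\|g_\perp\|_{r^2\mathcal A_\sigma}$, with no loss in $\delta$.*

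*Proof.* **Step 1: The transport part.** Put
$$\varphi=\int_0^\tau\frac a{a_0},\qquad \beta=\delta^{-2}\int_0^\tau\omega.$$
By (2.1) and (6.5), $\|\beta\|_{\rm Lip}=o(1)$. On the angular mode $j\ne0$,
$$
\mathcal D=\frac a{a_0}e^{-ij\beta}\big(\delta^2\partial_\varphi+ij\varpi\big)e^{ij\beta}. \tag{6.8}
$$
For $r\in\mathcal K$ we have $|1-e^{2\pi ij\varpi/\mu}|\ge C^{-1}\gamma|j|^{-3}$. By Duhamel's formula, $\mathcal D^{-1}$ maps $L^2_\tau$ to $C^0_\tau$ with norm at most $C(|j|/\delta)^p$. It is Lipschitz in $r\in\mathcal K$, with a bound of the same form.

**Step 2: The model operator.** Fix $\sigma_1=(\sigma+\sigma')/2$ and define
$$
\|\phi\|_\pm^2=\sum_je^{2\sigma_1|j|}\int_0^T\|\phi_j\|^2_{H^{\pm1}_\nu}\,d\tau,
$$
with the standard Sobolev norms for $j=0$. These norms are equivalent to the sum of the corresponding norms on the two slices $\operatorname{Im}\theta=\pm\sigma_1$.

Put $\mathcal V\phi=rF'\,\mathcal D^{-1}\partial_\theta(a\phi)$. By (6.8), $e^{ij\beta}\mathcal Ve^{-ij\beta}$ acts on the mode $e^{2\pi i\ell\varphi/T}e^{ij\theta}$ as the potential $V$ with $c=-\mu\ell/j$. Multiplication by $e^{ij\beta}$ is bounded on $H_\nu^{\pm1}$, uniformly in $j$. It conjugates $\partial_s$ to $\partial_s-ij\partial_s\beta$.

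We have $|\partial_s\beta|\le o(1)\,r\,\mathbf 1_{r\le2R}$. So this conjugation changes $\Delta$ by an operator of norm $o(1)$ from $H^1_\nu$ to $H^{-1}_{\nu+1}$, with values supported in $r\le2R$. Proposition 5.1, Plancherel's theorem in $\varphi$, and a Neumann series give
$$
\|\mathcal V\phi\|_-\le C\|\phi\|_+,\qquad \|(\Delta-\mathcal V)^{-1}g\|_+\le C\delta^{-4/5}\|g\|_- . \tag{6.9}
$$
For $|j|=1$, the Neumann series converges because of the second estimate in Proposition 5.1(2).

**Step 3: The geometric perturbation.** Let $\chi$ be a cutoff equal to $1$ for $r\le2R$ and to $0$ for $r\ge3R$. We claim that
$$
\|\chi(\mathcal N-\mathcal N_0)W\|_+\le C\delta\|W\|_-\qquad\text{for }W\text{ supported in }r\le R. \tag{6.10}
$$
By density, we may assume that $W$ is bounded and vanishes near $r=0$. We work on a slice at a fixed time.

The operator (2.3) is in divergence form and annihilates affine functions. Pulling it back by $X$, we find
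$$\operatorname{div}_{s,\theta}(\mathbb A\nabla_{s,\theta}\mathcal NW)=W,\qquad \mathbb A=\mathrm{Id}+O(\delta).$$
For $2R\le r\le3R$ and $r'\le3R/2$, the kernel of $\mathcal N-\mathcal N_0$ is $O(\delta/r')$. The same holds after at most one derivative in $(s,\theta)$ and one in $(s',\theta')$. Since $\nu>1$, the $H^1$ norm of $(\mathcal N-\mathcal N_0)W$ on this annulus is at most $C\delta\|W\|_-$.

The function $\phi_1=\chi(\mathcal N-\mathcal N_0)W$ satisfies
$$
\Delta\phi_1=\chi\operatorname{div}\big((\mathrm{Id}-\mathbb A)\nabla\mathcal NW\big)+[\Delta,\chi](\mathcal N-\mathcal N_0)W .
$$
Inverting $\Delta$ gives $\|\phi_1\|_+\le C\delta(\|\phi_1\|_++\|W\|_-)$, which proves (6.10).

**Step 4: Solution in the weighted space.** By (6.3), the second equation of (6.6) determines $(\hat P,\hat U_1)$ from $W$ and $g_P$, with
$$\|\hat P\|_{H^1_\tau}+|\hat U_1|\le C(\|W\|_-+\|g_P\|_{L^2}).$$
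Put $\phi=\mathcal N_0W+\chi\big((\mathcal N-\mathcal N_0)W+\Phi^1/a\big)$. By (6.4) and (6.10), system (6.6) is equivalent to
$$
h=\mathcal D^{-1}\big(g_\perp-a\,\partial_\theta\phi\big),\qquad W=\mathcal V\phi+W_0,\qquad \phi=\mathcal N_0W+\mathcal N_1W+\phi_0 .
$$
Here $W_0=-rF'\mathcal D^{-1}g_\perp$, the term $\phi_0$ is linear in $g_P$ with $\|\phi_0\|_+\le C\|g_P\|_{L^2}$, and $\|\mathcal N_1W\|_+\le C\delta\|W\|_-$. Thus
$$
(\Delta-\mathcal V-\Delta\mathcal N_1\mathcal V)\phi=W_0+\Delta\mathcal N_1W_0+\Delta\phi_0 .
$$
By (6.9), the last operator on the left is a perturbation of relative size $O(\delta^{1/5})$. There is a unique solution, and $\|\phi\|_+\le C\delta^{-p}(\sigma-\sigma')^{-p}\|g\|_\sigma$.

**Step 5: Regularity at the centre.** Each application of $\mathcal D^{-1}$ below narrows the strip slightly and costs a power of $\delta^{-1}$ and of $(\sigma-\sigma')^{-1}$. We omit these factors.

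The embedding $H^1\subset L^\infty$ and Step 1 give $h=O(r^{5/3})$ on $\mathcal K$, uniformly in time. Then $\hat P\in C^1$, and $\Phi^1$ is bounded in $r^2\mathcal A$ by (6.4). The density of $W\,ds\,d\theta$ with respect to $dy$ is $w=-F'h/r=O(r^{2/3})$.

Apply Lemma 4.1(2) to $\nabla\psi_W(X)$. It shows that
$$\partial_r\mathcal NW=2r\phi_*(\tau,\theta)+O(r^{5/3}),$$
where $\phi_*$ is a quadratic form in $(X/r)|_{r=0}$. In particular $\phi_*$ is $\pi$-periodic in $\theta$. Since $\mathcal D^{-1}$ is Lipschitz in $r$, we get $h=r^2h_*(\tau,\theta)+O(r^{8/3})$ with $h_*$ also $\pi$-periodic.

Now Lemma 4.1(3) applies, and improves the remainder in $\partial_r\mathcal NW$ to $O(r^2)$. So $\mathcal NW$ is bounded in $r^2\mathcal A$. Duhamel's formula gives $h\in C^0_\tau(r^2\mathcal A)$, and the equation then gives $\dot h\in C^0_\tau(r^2\mathcal A)$.

For (6.7), we have $h=(a_0/\varpi)\big(\partial_\theta^{-1}g_\perp-\mathcal N_0W\big)$. We apply Proposition 5.1 with $c=0$ and repeat Step 5. No power of $\delta$ is lost. ∎

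## 7. Approximate solution and right inverse

### 7.1. Approximate solution

**Proposition 7.1.** *For every $M$ there is a real state $\mathsf u_M$ with*
$$
\|\mathsf u_M-\mathsf u_0\|_{1/2}\le C_M\delta_1,\qquad \sup_\tau\|\omega_M\|_{\rm Lip}\le C_M\delta_1^2,\qquad \|\mathcal F(\mathsf u_M)\|_{1/2}\le C_M\delta^M .
$$
*There is also a linear map $\mathcal B$ on $\operatorname{Lip}(\mathcal K)$ with*
$$
\|\mathcal B\vartheta\|_{1/2}\le C_M\|\vartheta\|_{\rm Lip},\qquad \|D\mathcal F(\mathsf u_M)\mathcal B\vartheta-(0,\vartheta,0)\|_{1/2}\le C_M\delta^M\|\vartheta\|_{\rm Lip}.
$$

*Proof.* In this proof all functions are smooth in $\tau$, and estimates hold for every fixed number of time derivatives.

Let $\mathcal F^0$ be obtained from $\mathcal F$ by dropping $\delta^2\dot X$ and $H^1$. By Lemma 4.4, $\mathcal F-\mathcal F^0=O(\delta_1)$ on a complex ball. The first two components of $\mathcal F^0$ vanish at $X=y$, $\omega=\Theta=0$, for every $P$. In particular $\mathcal F^0(\mathsf u_0)=0$. For $\mathcal L=D\mathcal F^0(\mathsf u_0)$, the equation $\mathcal L\hat{\mathsf u}=g$ reads
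$$
a\,\partial_\theta\Big(\frac\varpi{a_0}h+\mathcal N_0W\Big)=g_\perp,\qquad \hat e_P=g_P,\qquad
\frac a{a_0}\varpi\,\partial_\theta k+\hat\omega-a\hat\Theta+a\,\mathcal Ch=g_\parallel .
$$
The operator $\mathcal C$ is bounded with the loss of one angular derivative. It commutes with rotations, so $\langle\mathcal Ch\rangle_\theta=0$.

We solve these equations in order, using (6.7) and (6.3). The angular mean of the third is
$$
\hat\omega-a\hat\Theta=\langle g_\parallel\rangle_\theta . \tag{7.1}
$$
It determines $\hat\omega$ and $\hat\Theta$, since $\langle\hat\omega\rangle_\tau=0$. The remaining part determines $k$ with $\langle k\rangle_\theta=0$. This defines a right inverse $\mathcal L^{-1}$, which narrows the strip but is bounded uniformly in $\delta$.

Put $\mathsf u_{n+1}=\mathsf u_n-\mathcal L^{-1}\mathcal F(\mathsf u_n)$ for $n<M$, with strips decreasing from $1$ to $3/4$. We have $D\mathcal F-\mathcal L=O(\delta_1)$ within distance $O(\delta_1)$ of $\mathsf u_0$. Induction gives
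$$\mathcal F(\mathsf u_n)=O(\delta_1^{n+1}),\qquad \mathsf u_{n+1}-\mathsf u_n=O(\delta_1^{n+1}).$$
In the same way, a Neumann series truncated after $M$ terms defines $\mathcal B$.

It remains to bound $\omega_M$. By (7.1), it suffices to prove that $\langle e_\parallel(\mathsf u_0)\rangle_\theta=O(\delta_1^2)$ in $\operatorname{Lip}$. At $\mathsf u_0$ we have $\mathbf b=0$ and $E=-\mathsf J\nabla H^1$. Hence
$$
\langle e_\parallel\rangle_\theta=-\frac1{r^2}\int_0^r\langle\Delta_xH^1\rangle_\theta\,r'dr' .
$$
By (2.3),
$$\Delta_xH^1=\frac{2\eta x_1}{1+2\eta x_1}\,\partial_2^2H=2\eta a\,x_1\partial_2^2H^0+O(\varepsilon\delta_1r).$$
The first term is odd in $x$ and has zero angular mean. The required bound follows. ∎

### 7.2. Right invertibility of the full operator

**Proposition 7.2.** *There is $p$ with the following property. Let $M=2p+4$, $\frac14\le\sigma'<\sigma\le\frac12$, and let $\mathsf u$ be real with $\|\mathsf u-\mathsf u_M\|_\sigma\le\delta^{p+3}$. For small $\delta$ there is a linear operator $\mathcal I=\mathcal I(\mathsf u)$ such that, with $\mathsf C=C\delta^{-p}(\sigma-\sigma')^{-p}$,*
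$$
\|\mathcal Ig\|_{\sigma'}\le\mathsf C\|g\|_\sigma,\qquad \|D\mathcal F(\mathsf u)\mathcal Ig-g\|_{\sigma'}\le\mathsf C\|\mathcal F(\mathsf u)\|_\sigma\|g\|_\sigma .
$$

*Proof.* The state $\mathsf u$ satisfies (6.5). We first take $\hat\Theta=0$ and solve (6.6). We then solve
$$
\mathcal Dk+\hat\omega+\vartheta(r)=g_\parallel-De_\parallel(\mathsf u)[hN,0,0,\hat P,\hat U_1].
$$
The angular mean of the right side determines $\hat\omega$ and $\vartheta$, and the rest determines $k$ through (6.8). Denote the resulting variation by $\mathcal Tg$, and put $\Pi g=\vartheta$. By (6.1), (6.2) and Cauchy's estimates,
$$
\|\mathcal Tg\|_{\sigma'}+\|\Pi g\|_{\rm Lip}\le\mathsf C\|g\|_\sigma,
$$
$$
\|D\mathcal F(\mathsf u)\mathcal Tg+(0,\Pi g,0)-g\|_{\sigma'}\le\mathsf C\|\mathcal F(\mathsf u)\|_\sigma\|g\|_\sigma .
$$
These estimates fix $p$, independently of $M$. They remain valid down to $\sigma'=1/8$, so $\|\Pi g\|_{\rm Lip}\le C\delta^{-p}\|g\|_\sigma$.

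It remains to remove $\Pi g$. Put $\mathcal E\vartheta=D\mathcal F(\mathsf u)\mathcal B\vartheta-(0,\vartheta,0)$. Proposition 7.1 and Lemma 4.4 give
$$\|\mathcal E\vartheta\|_\sigma\le C\delta^{p+3}\|\vartheta\|_{\rm Lip}.$$
Thus $\Pi\mathcal E$ has norm $O(\delta^3)$ on $\operatorname{Lip}(\mathcal K)$. The equation $\vartheta=\Pi(g-\mathcal E\vartheta)$ has a unique solution, and $\|\mathcal E\vartheta\|_\sigma\le\|g\|_\sigma$. The operator
$$\mathcal Ig=\mathcal T(g-\mathcal E\vartheta)+\mathcal B\vartheta$$
has the stated properties. ∎

## 8. Main result: construction of the solutions

### 8.1. Newton scheme

**Proposition 8.1.** *For small $\delta$ and every $(\varpi,m)\in\mathcal S$, there is a real state $\mathsf u$ with $\mathcal F(\mathsf u)=0$ and $\|\mathsf u-\mathsf u_0\|_{1/4}\le C\delta$. The map $(\varpi,m)\mapsto(a_0,\Theta)$ is continuous from $\mathcal S$ to $\mathbb R\times C([0,2R])$.*

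*Proof.* Put $\sigma_n=\frac14(1+2^{-n})$, $\mathsf u^0=\mathsf u_M$, and
$$\mathsf u^{n+1}=\mathsf u^n-\mathcal I(\mathsf u^n)\mathcal F(\mathsf u^n).$$
Let $\epsilon_n=\|\mathcal F(\mathsf u^n)\|_{\sigma_n}$. By Proposition 7.2 and the bound on $D^2\mathcal F$ from Lemma 4.4,
$$
\|\mathsf u^{n+1}-\mathsf u^n\|_{\sigma_{n+1}}\le C\delta^{-p}2^{pn}\epsilon_n,\qquad \epsilon_{n+1}\le C\delta^{-2p}4^{pn}\epsilon_n^2 .
$$
Since $\epsilon_0\le C\delta^{2p+4}$, induction gives $\epsilon_n\le\delta^{2p}(C\delta^4)^{2^n}$. The total displacement is $O(\delta^{p+4})$, so Proposition 7.2 applies at every step. The iterates converge to a zero of $\mathcal F$, uniformly on $\mathcal S$.

To prove continuity, let $(\varpi_i,m_i)\to(\varpi,m)$. The sets $\mathcal K_i$ are the images of $\mathcal K$ under the maps $\varpi_i^{-1}\circ\varpi$. These maps are uniformly bi-Lipschitz and converge to the identity. Hence $F_i'\to F'$ in $L^1$, and the extension operators preserve uniform convergence of equi-Lipschitz sequences.

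Say that states or errors *converge weakly* if they are bounded in their norms and their extensions converge uniformly for real $\theta$, together with the time derivatives in those norms. Angular derivatives then converge too, by holomorphy. We check that each operation used above preserves weak convergence.

For $\mathcal F$, the vorticities (4.2) are bounded and converge in $L^1$, so the velocities converge uniformly. Division by $r$ causes no difficulty, because the quotients are equi-Lipschitz. The same conclusion holds for $D\mathcal F$, which is a uniform limit of difference quotients.

The solutions of the linear problems in Sections 6 and 7 are uniformly Lipschitz in $(\tau,r)$ and holomorphic in $\theta$. By the Arzelà–Ascoli theorem they have convergent subsequences. Every limit solves the limiting problem, whose solution is unique with our normalizations. So the whole sequence converges, and its time derivatives converge by the equations. In Section 7.1, higher time derivatives converge by interpolation.

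The state $\mathsf u_0$ is continuous by the implicit function theorem. Each iterate is obtained from it by finitely many of these operations and uniformly convergent Neumann series. Hence each iterate is continuous, and so is the uniform limit. ∎

### 8.2. Removal of the counterterm and proof of Theorem 1.1

For $(\varpi,m)\in\mathcal S$, take $(a_0,\Theta)$ from Proposition 8.1 and define
$$
\tilde\varpi=a_0(\Omega_F-\Theta),\qquad \varpi^+=\tilde\varpi-\tilde\varpi(0)+\varpi_0,\qquad m^+=2\Big(\frac{\varpi_0}{a_0}+\Theta(0)\Big).
$$
We have $\|\Theta\|_{\rm Lip}\le C\delta$. By (3.2), (4.5) and (2.1),
$$
\|(\varpi^+)'-\bar a\Omega_f'\|_\infty\le C\gamma\le\gamma^{1/2},\qquad |m^+-f(0)|\le C(\delta+d\gamma)\le\gamma
$$
for small $\delta$. So $(\varpi,m)\mapsto(\varpi^+,m^+)$ is a continuous map of $\mathcal S$ into itself, and Schauder's theorem gives a fixed point.

Since $\Omega_F(0)=m/2$, the identity $m^+=m$ means $\tilde\varpi(0)=\varpi_0$. Then $\varpi^+=\varpi$ means $\varpi=a_0(\Omega_F-\Theta)$, that is, $\Lambda=0$. By Lemma 4.3, formula (4.2) defines a global solution of (1.1).

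The map $X$ is bi-Lipschitz in $y$ and $C^1$ in $\tau$, and $F$ is Lipschitz. Hence $q_1$ and $q_2$ are Lipschitz. Their supports have diameter $O(\varepsilon)$ and lie at distance comparable to $d$, so they are disjoint. The three-dimensional vorticity is Lipschitz with compact support. Schauder estimates give a $C^{1,\beta}$ velocity, and the Euler equations give a continuous time derivative. This proves (1).

The exchange relation and the circulations in (2) hold by construction. The impulse $\int\varrho q=\pi\big(1+d(P_1+P_1^\star)\big)$ is conserved and has time average $\pi$, so it equals $\pi$. Property (3) follows from $P=\xi/2+o(1)$.

Finally, $DX=\mathrm{Id}+O(\delta)$, $S=\mathrm{Id}+O(d)$ and $\mathbf b=O(\delta)$. Moreover $F'$ is bounded and $\|F'-f'\|_{L^1}\le C\gamma$. These facts give (4) and complete the proof of Theorem 1.1. ∎
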